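\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{lem}[Theo]{Lemma}
\newtheorem{prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[Theo]{Definition}
\theoremstyle{remark}
\newtheorem{Rema}[Theo]{Remark}

\newcommand{\DD}{\textnormal{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for the supercritical Boussinesq system]
{On the finite time blow-up for the Boussinesq system with supercritical viscosity in critical Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Boussinesq system with viscosity $|\DD|^\alpha$ and no thermal diffusion. For $\alpha=1$, Hmidi, Keraani and Rousset proved global well-posedness for densities in $L^2\cap B^0_{\infty,1}$. For $0<\alpha<1$ the system is locally well-posed for $v^0\in L^2\cap B^1_{\infty,1}$ and $\rho^0\in L^2\cap B^{1-\alpha}_{\infty,1}$. We prove that, for every such $\alpha$, a solution in this class can blow up in finite time. There is no force and no boundary, the fluid is initially at rest, and the initial density is compactly supported and smooth outside one point.
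\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

We study the two-dimensional Boussinesq system with a fractional viscosity and without thermal diffusion,
\begin{equation}\label{B}
\left\{\begin{array}{l}
\partial_t v+v\cdot\nabla v+|\DD|^\alpha v+\nabla p=\rho\,e_2,\qquad (t,x)\in\RR_+\times\RR^2,\\
\partial_t\rho+v\cdot\nabla\rho=0,\\
\dv v=0,\\
v_{|t=0}=v^0,\quad \rho_{|t=0}=\rho^0 .
\end{array}\right.
\end{equation}
The unknowns are the velocity $v=(v^1,v^2)$, the pressure $p$ and the density (or temperature) $\rho$. We write $e_2=(0,1)$ and $|\DD|^\alpha=(-\Delta)^{\alpha/2}$. The vorticity $\omega=\partial_1v^2-\partial_2v^1$ solves
$$\partial_t\omega+v\cdot\nabla\omega+|\DD|^\alpha\omega=\partial_1\rho .$$
The viscosity compensates the derivative on the right-hand side exactly when $\alpha\ge1$. The range $0<\alpha<1$ is called supercritical.

For $\alpha=2$, global regularity was proved by Chae \cite{Ch} and by Hou and Li \cite{HL}. The critical case $\alpha=1$ is due to Hmidi, Keraani and Rousset \cite{HKR}. They obtain a unique global solution when $\rho^0\in L^2\cap B^0_{\infty,1}$ and $v^0\in H^1\cap\dot W^{1,p}$ with $2<p<\infty$. For $\alpha<1$ there are global results when enough thermal diffusion is added, see \cite{JMWZ}. For the system \eqref{B} itself, global well-posedness has remained open.

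In the opposite direction, the inviscid system is known to develop singularities. For H\"older data we refer to Chen and Hou \cite{CH} and to Elgindi and Pasqualotto \cite{EP}. For smooth data we refer to the recent works \cite{CHX} and \cite[Theorem 1.4]{SWZ}, and to \cite{Da,Zh} for the porous media equation. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ2} obtained blow-up for the forced three-dimensional Navier--Stokes equations with a viscosity of small order. We know of no blow-up result for \eqref{B} with $\alpha>0$ in a class where it is locally well-posed.

Two ideas underlie the global theory in critical spaces. They are combined in the work of Sulaiman \cite{Su} on the axisymmetric Euler--Boussinesq system. The first one, from \cite{HKR,HR}, is to couple the vorticity and the density. Here the coupling function is $\Gamma=\omega-\partial_1|\DD|^{-\alpha}\rho$, and it satisfies
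$$\partial_t\Gamma+v\cdot\nabla\Gamma+|\DD|^\alpha\Gamma=[\partial_1|\DD|^{-\alpha},v\cdot\nabla]\rho .$$
At small scales $\Gamma$ is negligible, so that $\nabla v$ behaves like $|\DD|^{1-\alpha}\rho$. The critical space for the density is therefore $B^{1-\alpha}_{\infty,1}$.

The second idea, due to Vishik \cite{Vi} and to Abidi, Hmidi and Keraani \cite{AHK}, is to split the transported quantity according to the initial frequencies and to follow each piece separately. A piece keeps its amplitude, while its frequency may be multiplied by $e^{U(t)}$, where $U(t)=\int_0^t\|\nabla v\|_{L^\infty}d\tau$. This costs a factor $1+U$ in $B^0_{\infty,1}$, and Gronwall's lemma applies. In $B^{1-\alpha}_{\infty,1}$ it costs $e^{(1-\alpha)U}$. We show that this loss does occur and that it can be fed back into $U$. Our main result is as follows.

\begin{Theo}\label{main}
Let $0<\alpha<1$ and $\varepsilon_0>0$. There exists $\rho^0\in B^{1-\alpha}_{\infty,1}(\RR^2)$, smooth outside the origin, supported in $\{|x|\le\varepsilon_0\}$ and with $\|\rho^0\|_{L^\infty}\le\varepsilon_0$, such that the unique maximal solution
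$$v\in\mathcal C\big([0,T^*);L^2\cap B^1_{\infty,1}\big),\qquad \rho\in\mathcal C\big([0,T^*);L^2\cap B^{1-\alpha}_{\infty,1}\big)$$
of \eqref{B} with $v^0=0$ has a lifespan $T^*\le1$. Moreover,
$$\int_0^{T^*}\|\omega(t)\|_{L^\infty}dt=+\infty\qquad\text{and}\qquad\lim_{t\to T^*}\|\rho(t)\|_{C^{1-\alpha}}=+\infty .$$
\end{Theo}

\begin{Rema}
Local well-posedness in this class is proved in Proposition \ref{local}. For $\alpha=1$ and $v^0=0$, all the corresponding data give global solutions by \cite{HKR}. Thus $\alpha=1$ is the exact threshold for global well-posedness in critical Besov spaces.
\end{Rema}

\begin{Rema}
The construction gives no regularity of $\rho^0$ at the origin beyond the critical one. It does not decide whether solutions with $C^\infty$ data can blow up.
\end{Rema}

Let us describe the proof. The density is a sum of layers living at widely separated scales. Each layer sees the previous ones only through a linear deformation $\diag(e^{y(t)},e^{-y(t)})$. A horizontal stratification whose critical norm is initially about $e^{-(1-\alpha)Y}$ has size about one when $y$ reaches $Y$. By itself it produces no velocity. However, it is Rayleigh--Taylor unstable, and we let it amplify a tiny long wave. The growth stops when the layer is flattened further, and the long wave then makes a positive contribution to $\dot y$. Increasing $y$ thus becomes exponentially cheap, and we can send $y$ to infinity at a finite total cost. The main difficulty is that the harmonics of the long wave are unstable too. We show that the $n$-th harmonic grows no faster than the $n$-th power of the wave (Lemma \ref{harm}).

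Nested layers, the outer ones straining the inner ones, appear in \cite{BL,CMZ1,BC}. A cascade of instabilities of thin filaments was studied numerically for the quasi-geostrophic equation in \cite{SD}. The three-term Fourier recursion goes back to Meshalkin and Sinai \cite{MS}, and the expansion in powers of an unstable mode to Grenier \cite{Gr}.

Section \ref{s2} contains the notation and the local theory. In Section \ref{s3} we show how to insert a layer into a smooth solution. Theorem \ref{main} is proved in Section \ref{s4}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
\begin{itemize}
\item We fix $0<\alpha<1$ and set $\delta=1-\alpha$.
\item $a\lesssim b$ means $a\le Cb$. Unless otherwise stated, the constants $c,C>0$ depend only on $\alpha$.
\item $\xi^\perp=(-\xi_2,\xi_1)$ and $U(t)=\int_0^t\|\nabla v(\tau)\|_{L^\infty}d\tau$. The flow of $v$ is denoted by $\psi$.
\item $\cS$ is the Fourier multiplier with symbol $\xi_1\xi^\perp|\xi|^{-2-\alpha}$. Thus $u=\cS w$ solves $|\DD|^\alpha u+\nabla\pi=we_2$, $\dv u=0$, and $\Gamma=\operatorname{curl}(v-\cS\rho)$. We also apply $\cS$ to periodic functions with zero mean.
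\item A solution of \eqref{B} is \emph{smooth} if it is $C^\infty$ in time with values in every $H^s$. By the classical energy estimates, a smooth solution can be continued as long as $U(t)$ is finite.
\end{itemize}

\subsection{Littlewood--Paley decomposition and Besov spaces}
Let $(\Delta_j)_{j\ge-1}$ be the usual dyadic blocks, see \cite{BCD}. We set
$$\|f\|_{B^s_{p,r}}=\big\|(2^{js}\|\Delta_jf\|_{L^p})_j\big\|_{\ell^r},\qquad
\|f\|_{\widetilde L^\infty_tB^s_{\infty,1}}=\sum_j2^{js}\|\Delta_jf\|_{L^\infty_tL^\infty}.$$
Since $\|\Delta_jf\|_{L^\infty}\lesssim\min(\|f\|_{L^\infty},2^{-j}\|\nabla f\|_{L^\infty})$ for $j\ge0$, we have
\begin{equation}\label{interp}
\|f\|_{B^\delta_{\infty,1}}\lesssim\|f\|_{L^\infty}+\|f\|_{L^\infty}^{\alpha}\|\nabla f\|_{L^\infty}^{\delta},
\end{equation}
and likewise in $\widetilde L^\infty_tB^\delta_{\infty,1}$. We recall two known facts. If $\dv v=0$ and $|s|<1$, then (see \cite[Lemma 2.100]{BCD})
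\begin{equation}\label{comm}
\big\|(2^{js}\|[\Delta_j,v\cdot\nabla]f\|_{L^p})_j\big\|_{\ell^r}\le C_s\|\nabla v\|_{L^\infty}\|f\|_{B^s_{p,r}} .
\end{equation}
If $f\in L^2$ is real, $j\ge0$, and $|\Delta_jf|$ is maximal at $x$, then (see \cite{WZ})
\begin{equation}\label{maxp}
\operatorname{sgn}(\Delta_jf(x))\,|\DD|^\alpha\Delta_jf(x)\ge c\,2^{j\alpha}\|\Delta_jf\|_{L^\infty}.
\end{equation}

\subsection{About the local theory}
Let $\cX=(L^2\cap B^1_{\infty,1})\times(L^2\cap B^\delta_{\infty,1})$.

\begin{prop}\label{local}
Every smooth solution of \eqref{B} satisfies
\begin{equation}\label{apriori}
\|v\|_{\widetilde L^\infty_tB^1_{\infty,1}}+\|\rho\|_{\widetilde L^\infty_tB^\delta_{\infty,1}}\lesssim(1+t)e^{CU(t)}\|(v^0,\rho^0)\|_{\cX}.
\end{equation}
For $(v^0,\rho^0)\in\cX$ with $\dv v^0=0$, the system has a maximal solution in $\mathcal C([0,T^*);\cX)$ with $T^*>0$. Uniqueness holds in $L^\infty([0,T];\cX)$.
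\end{prop}

\begin{proof}
As in \cite{AHK,Su}, write $\rho=\sum_j\widetilde\rho_j$, where $\widetilde\rho_j$ is transported by $v$ and equals $\Delta_j\rho^0$ at $t=0$. Then
$$\|\widetilde\rho_j(t)\|_{L^\infty}=\|\Delta_j\rho^0\|_{L^\infty},\qquad\|\nabla\widetilde\rho_j(t)\|_{L^\infty}\lesssim2^je^{U(t)}\|\Delta_j\rho^0\|_{L^\infty}.$$
By \eqref{interp} we get $\|\rho\|_{\widetilde L^\infty_tB^\delta_{\infty,1}}\lesssim e^{\delta U(t)}\|\rho^0\|_{B^\delta_{\infty,1}}$. For $j\ge0$, the vorticity equation and \eqref{maxp} give
$$\|\Delta_j\omega\|_{L^\infty_tL^\infty}\lesssim\|\Delta_j\omega^0\|_{L^\infty}+2^{j\delta}\|\Delta_j\rho\|_{L^\infty_tL^\infty}+\|[\Delta_j,v\cdot\nabla]\omega\|_{L^1_tL^\infty}.$$
The low frequencies are controlled by $\|v(t)\|_{L^2}\le\|v^0\|_{L^2}+t\|\rho^0\|_{L^2}$. Summing in $j$ and using \eqref{comm} and Gronwall's lemma, we obtain \eqref{apriori}.

Let $(u,\theta)$ be the difference of two solutions in $L^\infty([0,T];\cX)$. Since $\dv u=0$, Bony's decomposition gives $\|u\cdot\nabla\rho\|_{H^{-\alpha}}\lesssim\|u\|_{L^2}\|\rho\|_{B^\delta_{\infty,1}}$. Set $X^2=\|u\|^2_{B^{-\alpha/2}_{2,2}}+\|\theta\|^2_{B^{-\alpha}_{2,2}}$. Energy estimates and \eqref{comm} yield
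$$\frac d{dt}X^2+c\|u\|_{L^2}^2\le C X^2+CX\|u\|_{L^2},$$
with $C$ depending on the norms of the two solutions. This proves uniqueness.

For existence we truncate the data in frequency. Since $\|\nabla v\|_{L^\infty}\lesssim\|v\|_{B^1_{\infty,1}}$, the estimate \eqref{apriori} gives uniform bounds on a common time interval. The last inequality gives convergence. Continuity in time follows as usual from the $\widetilde L^\infty_t$ bounds.
\end{proof}

\section{Study of layers at small scales}\label{s3}

A scalar function is called \emph{symmetric} if it is even in $x_1$ and odd in $x_2$. We call \emph{admissible} a smooth solution of \eqref{B} on $[0,1]$ with $v^0=0$ and with $\rho^0\in C_c^\infty$ symmetric. By uniqueness, $\rho(t)$ is then symmetric and the flow commutes with the reflections in the two axes. Hence the axes are invariant, $v(t,0)=0$, and
$$\nabla\psi(t,0)=\diag(e^{y(t)},e^{-y(t)}),\qquad y(t):=\int_0^t\partial_1v^1(\tau,0)\,d\tau .$$
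We call $y$ the \emph{path} of the solution.

Let $F:[0,1]\to SL_2(\RR)$ be smooth with $F(0)=I$, and let $A=\dot FF^{-1}$. A very small layer which undergoes the deformation $F$, and for which $\Gamma=0$, obeys
\begin{equation}\label{cell}
\partial_tw+(A(t)x+\cS w)\cdot\nabla w=0 .
\end{equation}
In terms of $W(t,X)=w(t,F(t)X)$ this reads
\begin{equation}\label{cellL}
\partial_tW+\cS_FW\cdot\nabla W=0,\qquad\text{where $\cS_F$ has symbol }\ \frac{(F^{-T}\xi)_1}{|F^{-T}\xi|^{2+\alpha}}\,\xi^\perp .
\end{equation}

\begin{defi}
A \emph{cell over} $F$ is a family $(w_\lambda)_{0\le\lambda\le1}$ of solutions of \eqref{cell} on $[0,1]$, smooth in $(\lambda,t,x)$, such that $w_0=0$ and the functions $W_\lambda(t)$ have zero mean and are periodic with respect to a fixed lattice. Its \emph{size} is
$$\cN(t)=\sum_\xi|F(t)^{-T}\xi|^\delta\sup_\lambda|\widehat W_\lambda(t,\xi)|,$$
where $\widehat W_\lambda(t,\xi)$ are the Fourier coefficients.
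\end{defi}

The parameter $\lambda$ only serves to cut off $w_1$ in space. The next result says that any cell can be inserted into an admissible solution.

\begin{prop}\label{insert}
Let $(v,\rho)$ be admissible, let $q(t)=\psi(t,x_0)$, and let $(w_\lambda)$ be a cell over $F=\nabla\psi(\cdot,x_0)$. Assume that either $x_0=0$ and the cell is symmetric, or $x_0$ lies on neither axis. For every $\varepsilon>0$ there are $\ell\in(0,\varepsilon)$ and an admissible solution $(\widetilde v,\widetilde\rho)$, with path $\widetilde y$, which has the following properties.
\begin{enumerate}
\item The function $\widetilde\rho^{\,0}-\rho^0$ is supported in $\{|x|\le|x_0|+\varepsilon\}$, and
$$\|\widetilde\rho^{\,0}-\rho^0\|_{B^\delta_{\infty,1}}\le C\cN(0)+\varepsilon,\qquad\sup_{t\le1}\|(\widetilde v-v,\widetilde\rho-\rho)(t)\|_{L^2\cap L^\infty}\le\varepsilon .$$
\item For $t\le1$, we have $\int_0^t\|\nabla(\widetilde v-v)\|_{L^\infty}d\tau\le C\int_0^t\cN d\tau+\varepsilon$.
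\item With $B=\{|x|\le1/\varepsilon\}$, we have
\begin{gather*}
\sup_{t\le1}\|\ell^\alpha(\nabla\widetilde\rho)(t,q+\ell\,\cdot)-\nabla w_1(t)\|_{L^\infty(B)}\le\varepsilon,\\
\int_0^1\|(\nabla\widetilde v)(t,q+\ell\,\cdot)-A(t)-\nabla\cS w_1(t)\|_{L^\infty(B)}dt\le\varepsilon .
\end{gather*}
\item If $x_0\ne0$, then $\|\frac d{dt}(\widetilde y-y)\|_{L^1(0,1)}\le\varepsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1 and 2 the constants may depend on $(v,\rho)$ and on the cell. In Step 2 they may also depend on the parameter $K$ of Step 1.

\smallskip\noindent\underline{Step 1: localization.}
Fix $2/\delta<p<\infty$ and a radial function $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\chi=1$ on the unit ball. For large $K$, set
$$W^K=W_\lambda\big|_{\lambda=\chi(X/K)}=\sum_{\xi\ne0}c_\xi(t,X/K)e^{i\xi\cdot X},\qquad V^K=(\cS_FW_\lambda)\big|_{\lambda=\chi(X/K)} .$$
The functions $c_\xi$ are supported in $\operatorname{supp}\chi$, and all their $C^k$ norms decay rapidly in $\xi$.

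Let $m$ be a symbol which is smooth outside $0$ and homogeneous of degree $-\alpha$. For $\xi\neq0$ in the dual lattice we have $|m(\xi+\zeta)-m(\xi)|\lesssim|\zeta|(1+|\xi+\zeta|^{-\alpha})$. Since $\alpha p'<2$, the Hausdorff--Young inequality gives
\begin{equation}\label{HY}
\big\|(m(\DD)-m(\xi))\big[c_\xi(t,\cdot/K)e^{i\xi\cdot X}\big]\big\|_{W^{3,p}}\le C_\xi K^{-1+2/p},
\end{equation}
with $C_\xi$ rapidly decaying. In particular $\|\cS_FW^K-V^K\|_{W^{3,p}}\lesssim K^{-1+2/p}$.

The error made by $W^K$ in \eqref{cellL} is
$$r=\dv\big(W^K(\cS_FW^K-V^K)\big)+K^{-1}(\nabla\chi)(X/K)\cdot\partial_\lambda(W_\lambda\cS_FW_\lambda)\big|_{\lambda=\chi(X/K)} .$$
We measure it in the norm $\|f\|_*=\|f\|_{W^{2,p}}+\||\DD|^{-\alpha}f\|_{L^p}$. By Mikhlin's theorem,
\begin{equation}\label{mik}
\||\DD|^{-\alpha}\dv g\|_{L^p}\lesssim\|g\|_{W^{1,p}},\qquad\|\cS_Ff\|_{W^{2,p}}\lesssim\|f\|_* .
\end{equation}
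The first term of $r$ is therefore $O(K^{-1+2/p})$. We expand the second term in a Fourier series, as we did for $W^K$. By \eqref{HY}, the nonzero modes contribute $O(K^{-1+2/p})$. By scaling, the zero mode contributes $O(K^{-1+\alpha+2/p})$. Hence $\|r\|_*\lesssim K^{-\delta+2/p}$, which tends to $0$.

Let $\overline W$ be the smooth, compactly supported local solution of \eqref{cellL} on $\RR^2$ with datum $W^K(0)$. It is given by the energy method, and it persists as long as $\overline W$ and $\cS_F\overline W$ are bounded in $C^1$. The difference $\phi=\overline W-W^K$ solves
$$\partial_t\phi+\cS_F\overline W\cdot\nabla\phi+\cS_F\phi\cdot\nabla W^K=-r,\qquad\phi(0)=0 .$$
Here $W^K$ is bounded in $C^3$ and $\cS_FW^K$ is bounded in $C^2$, uniformly in $K$, and $W^{2,p}\subset C^1$. We estimate the derivatives of $\phi$ of order at most two in $L^p$. We estimate $|\DD|^{-\alpha}\phi$ by writing the equation in divergence form and using \eqref{mik}. This gives
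$$\frac d{dt}\|\phi\|_*\lesssim\|\phi\|_*+\|\phi\|_*^2+\|r\|_* .$$
Thus $\overline W$ exists on $[0,1]$ for large $K$, and
\begin{equation}\label{loc}
\sup_{t\le1}\big(\|\overline W-W^K\|_{C^1}+\|\cS_F\overline W-V^K\|_{C^1}\big)\longrightarrow0\qquad(K\to\infty).
\end{equation}

Put $\overline w(t,x)=\overline W(t,F^{-1}x)$. It solves \eqref{cell}, and it is symmetric if the cell is. By \eqref{loc}, $\|\nabla\cS\overline w(t)\|_{L^\infty}\le\cN(t)+o(1)$, and $(\overline w,\cS\overline w)\to(w_1,\cS w_1)$ in $C^1(B)$, uniformly in $t$. Applying \eqref{interp} to each term of $W^K$, we also get
\begin{equation}\label{cost}
\limsup_{\ell\to0}\|\ell^\delta\overline w(0,\cdot/\ell)\|_{B^\delta_{\infty,1}}\le C\cN(0)+o(1),
\end{equation}
where $C$ depends only on $\alpha$. We now fix $K$ large.

\smallskip\noindent\underline{Step 2: insertion.}
If $x_0=0$, let $w^a=\overline w$. Otherwise let $w^a$ be the symmetric function obtained by adding to $\overline w(t,x-q(t)/\ell)$ its three signed reflections. The four centers are at distance $\gtrsim1/\ell$ from each other and from the origin. Set $u^a=\cS w^a$.

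Let $(\widetilde v,\widetilde\rho)$ be the smooth local solution with data $(0,\rho^0+\ell^\delta w^a(0,\cdot/\ell))$. Define $f$ and $g$ by
$$\widetilde\rho=\rho+\ell^\delta(w^a+f)(t,x/\ell),\qquad\widetilde v=v+\ell\,(u^a+g)(t,x/\ell).$$
Thus $f(0)=0$ and $g(0)=-u^a(0)$. Let $a(t,x)=\ell^{-1}v(t,\ell x)+u^a(t,x)$ and $\Theta(t,x)=(\nabla\rho)(t,\ell x)$. Then
\begin{align*}
&\partial_tf+(a+g)\cdot\nabla f=-g\cdot\nabla w^a-\ell^\alpha g\cdot\Theta-r_1,\\
&\ell^\alpha\big(\partial_tg+(a+g)\cdot\nabla g+g\cdot\nabla a+r_2\big)+|\DD|^\alpha g+\nabla\pi=fe_2,
\end{align*}
where
$$r_1=\partial_tw^a+a\cdot\nabla w^a+\ell^\alpha u^a\cdot\Theta,\qquad r_2=\partial_tu^a+a\cdot\nabla u^a+u^a\cdot(\nabla v)(t,\ell x).$$

Define $s\in(1,2)$ by $\frac1s=\frac12+\frac\alpha4$, so that $\dot H^{\alpha/2}\subset L^{s'}$. The functions $\nabla a$ and $\Theta$ are bounded in $C^3$ uniformly in $\ell$, and $\|\Theta\|_{L^{4/\alpha}}\lesssim\ell^{-\alpha/2}$. Hence
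\begin{equation}\label{theta}
\|\ell^\alpha u\cdot\Theta\|_{H^3\cap L^s}\lesssim\ell^{\alpha/2}\|u\|_{H^3}.
\end{equation}
Since $\overline w$ has compact support, $|\nabla^k\cS\overline w|+|\nabla^k\partial_t\cS\overline w|\lesssim\langle x\rangle^{\alpha-2-k}$, and $\langle x\rangle^{\alpha-2}\in L^2$. Furthermore, the field $\ell^{-1}(v(t,q+\ell x)-\dot q)$ is $O(|x|)$ and tends to $Ax$ in $C^3_{loc}$. Using \eqref{cell} and \eqref{theta}, we conclude that $r_2$ is bounded in $H^3$ and that $r_1\to0$ in $H^3\cap L^s$ as $\ell\to0$, uniformly in $t$.

Set
$$\mathcal E=\|f\|_{H^3}^2+\|f\|_{L^s}^2+\ell^\alpha\|g\|_{H^3}^2,\qquad\mathcal D=\||\DD|^{\alpha/2}g\|_{H^3}.$$
We have $\|g\|_{L^{s'}}+\|\nabla g\|_{H^2}\lesssim\mathcal D$. Therefore $|(fe_2,g)_{H^3}|\lesssim\mathcal E^{1/2}\mathcal D$ and $\|g\cdot\nabla w^a\|_{H^3\cap L^s}\lesssim\mathcal D$. Together with \eqref{theta}, the energy estimates give
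$$\dot{\mathcal E}+2\mathcal D^2\le C(1+\mathcal D)\mathcal E+C\mathcal E^{1/2}(\mathcal D+o(1)),$$
and so $\dot{\mathcal E}+\mathcal D^2\le C(\mathcal E+\mathcal E^2)+o(1)$. Since $\mathcal E(0)=O(\ell^\alpha)$, the solution is smooth on $[0,1]$ for small $\ell$, and
$$\sup_{t\le1}\mathcal E+\int_0^1\mathcal D^2dt\longrightarrow0 .$$
In particular $f\to0$ in $L^\infty_tC^1$, $\ell g\to0$ in $L^\infty_tH^3$, and $\nabla g\to0$ in $L^2_tL^\infty$. Together with Step 1 this proves (1), (2) and (3). If $x_0\ne0$, then $\nabla u^a(t,0)\to0$ uniformly in $t$, which gives (4).
\end{proof}

\section{Proof of main result}\label{s4}

For a path $y$ and $V\ge1$, set
$$d_V(y)=\int_0^1\operatorname{dist}(\dot y(t),[0,V])\,dt .$$
If $d_V(y)\le1$, then the negative part of $\dot y$ has integral at most $1$, and
\begin{equation}\label{mono}
-1\le y(t)-y(s)\le V(t-s)+1\qquad(s\le t).
\end{equation}
The strain produced by a layer will be described by the function
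$$G(s)=\frac{e^{(1+\alpha)s}}{(1+e^{4s})^{1+\alpha/2}},\qquad 0<G(s)\le e^{-|s|}.$$

\subsection{A priori estimates}
Given a large number $Z$, we write
$$R=e^Z,\qquad b=R^{-P},\qquad\kappa=10P/\delta,\qquad Y=\kappa Z,\qquad z(t)=y(t)-Y .$$
Here $P\ge10$ is an absolute constant, which is fixed in \S\ref{nonlin}. All the statements below hold for $Z$ larger than a number depending only on $\alpha$. The core of the proof is the following construction.

\begin{prop}\label{amp}
Let $y$ be a path such that $d_V(y)\le1$ and $Z-1\le z(1)\le\frac65Z$, where $1\le V\le e^{\sqrt Z}$. Let $h\in[\frac45Z,\frac65Z]$ with $e^{2h}\in\NN$. Set $\gamma=VY^2$, and let $t_*$ be the first time at which $z=Z/2$. Then there is a symmetric cell over $\diag(e^y,e^{-y})$ with the following properties.
\begin{enumerate}
\item $\cN(t)\le2\gamma e^{\delta z(t)}$ whenever $z(t)\le-2$.
\item $|\partial_1(\cS w_1)^1(t,0)-b\,G(z(t)-h)|\le bR^{-1/2}$ on $[0,1]$.
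\item $|w_1(t,0,\frac\pi2e^{-z(t)})|\ge\gamma/2$ on $[0,1]$.
\item Along some trajectory of $Ax+\cS w_1$, we have $|\nabla w_1|\le2\gamma e^z$ on $[0,1]$ and $|\partial_1w_1|\ge2b/R$ on $[t_*-b/R,t_*]$.
\end{enumerate}
\end{prop}

We call this cell the \emph{amplifier with center} $h$. The rest of this subsection is devoted to its construction. We shall use constantly that $Y^2\le\gamma\le R^{o(1)}$ and that, by \eqref{mono}, $-Y-1\le z\le\frac65Z+1$.

We look for the cell in the form $w(t,x)=W(t,e^{-z}x_1,e^zx_2)$. These variables differ from those of \eqref{cellL} by a constant linear map. Put
$$k=e^{-2z},\qquad\eta=e^{-2h}\in[R^{-2.4},R^{-1.6}],\qquad M(k,x)=\frac{k^2}{(k^2+x^2)^{1+\alpha/2}} .$$
The frequencies of $W$ will lie in $\ZZ\times\eta\ZZ$. The equation is $\partial_tW+\cS_zW\cdot\nabla W=0$, where $\cS_z$ has the symbol
\begin{equation}\label{symb}
\cS_z(\xi)=e^{\delta z}M(|\xi_1|k,\xi_2)\,(-\xi_2/\xi_1,\,1)\quad\text{if }\xi_1\ne0,\qquad\cS_z(0,\xi_2)=0 .
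\end{equation}
Since $M(k,x)\le k^{-\alpha}$ and $|x|M(k,x)\le k^\delta$, its components satisfy
\begin{equation}\label{symb2}
|\cS_z^2(\xi)|\le e^{(1+\alpha)z}\lesssim R^{2.4},\qquad|\cS^1_z(\xi)|\le\min\big(e^{-\delta z},\,e^{(1+\alpha)z}|\xi_2|\big).
\end{equation}
Note also that $\partial_1(\cS w)^1(t,0)=\partial_1(\cS_zW)^1(t,0)$.

The stratification $-\gamma\sin X_2$ is a stationary solution with zero velocity. The linearized equation around it is
\begin{equation}\label{lin}
\partial_t\vartheta=\mathcal L\vartheta:=\gamma\cos X_2\,(\cS_z\vartheta)^2 .
\end{equation}
We use the norms $\|\vartheta\|_\sigma^2=\sum_\xi e^{2\sigma|\xi_2|}|\widehat\vartheta(\xi)|^2$, always with $0\le\sigma\le R^{-6}$.

\subsubsection{Estimates of the unstable mode}
The function
$$\vartheta_1=-\cos X_1\sum_{j\in\ZZ}f_j(t)\sin((j+\eta)X_2)$$
solves \eqref{lin} provided that
\begin{equation}\label{chain}
\dot f_j=\frac\gamma2(m_{j-1}f_{j-1}+m_{j+1}f_{j+1}),\qquad m_j=e^{\delta z}M(k,j+\eta).
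\end{equation}
We take $f_j(0)=1$ for $|j|\le1$ and $f_j(0)=0$ otherwise. We have
\begin{equation}\label{mj}
m_0\le e^{(1+\alpha)z},\qquad m_j\lesssim\min(1,e^{-(3+\alpha)z})\quad(j\ne0).
\end{equation}
Define
$$E(t)=e^t\sqrt{f_0(f_1+f_{-1})},\qquad\mu(k)=\Big(\frac{M(k,0)M(k,1)}2\Big)^{1/2}=\frac{k^{1-\alpha/2}}{\sqrt2\,(1+k^2)^{(2+\alpha)/4}} .$$
Observe that $e^{\delta z}\mu(k)\le e^{-|z|}$ and that $|\partial_x\log M(k,x)|\le2/k$.

\begin{lem}\label{mode}
On $[0,1]$ the following estimates hold.
\begin{enumerate}
\item[(a)] $E\le R^2f_0$ and $\|\vartheta_1\|_\sigma\le R^2E$.
\item[(b)] $\dot E\ge\gamma e^{\delta z}\mu(k)E$. If $z(t)\le-2$, then $E(t)\le e^{-cY^2}E(1)$.
\item[(c)] $0\le f_0(1)-f_0(t)\lesssim\gamma^2\min(1,e^{-2z(t)})f_0(1)$.
\item[(d)] $|\partial_1(\cS_z\vartheta_1)^1(t,0)-e^{-\delta h}f_0(1)G(z-h)|\lesssim\gamma^7\eta f_0(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
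Write $f=\sum_{r\ge0}f^{(r)}$, where $f^{(r)}$ is the term of order $r$ in the Picard series of \eqref{chain}. It is nonnegative, nondecreasing in $t$, and supported in $|j|\le r+1$. It is a sum, over nearest-neighbor walks $j_1,j_2,\dots$, of integrals of
$$(\gamma/2)^rm_{j_1}(s_1)\cdots m_{j_r}(s_r)\qquad\text{over }s_1\le\dots\le s_r .$$
Each factor $m_0(s_i)$ with $i<r$ is followed by $m_{\pm1}(s_{i+1})$. By \eqref{mj} and \eqref{mono}, the product of these two factors is bounded. Hence $\|f^{(r)}\|_{\ell^1}\le R^3(C\gamma)^r/r!$, and
\begin{equation}\label{tail}
\sum_{r>\gamma^2}\sum_je^{|j|}f_j^{(r)}\le e^{-\gamma^2}\le\eta .
\end{equation}

Consider the cone of nonnegative sequences such that $f_i\ge f_j$ whenever $i-j$ is even and $|i+\eta|\le|j+\eta|$. It is stable under multiplication by $(m_j)$. It is also stable under $f\mapsto(f_{j-1}+f_{j+1})_j$. Indeed, if $|x|\le|x'|$ and $x-x'\in2\ZZ\setminus\{0\}$, then $|x|+|x'|\ge2$, and so $\big||x|\pm1\big|\le|x'|\pm1$. Therefore $f(t)$ stays in this cone. It follows that $\max_jf_j=\max(f_0,f_{-1})$ and
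$$\dot f_{-1}\le\gamma m_0f_0,\qquad\dot f_0\le\gamma m_{-1}f_{-1}.$$
Integrating, and using \eqref{mj} and \eqref{mono}, we find
\begin{equation}\label{ratio}
\max_jf_j\lesssim\gamma(1+e^{(1+\alpha)z})f_0,\qquad f_0\lesssim\gamma f_{-1}.
\end{equation}
Thus $E\le R^2f_0$ and $\max_jf_j\le R^{3/2}E$. With \eqref{tail}, this gives (a). We also obtain $\dot f_0\lesssim\gamma^2\min(1,e^{-2z})f_0$, which gives (c).

Next, $\dot f_0\ge\frac\gamma2m_1(f_1+f_{-1})$ and $\frac d{dt}(f_1+f_{-1})\ge\gamma m_0f_0$. By the inequality between the arithmetic and geometric means,
$$\dot E/E\ge1+\gamma\sqrt{m_0m_1/2}\ge1+e^{-2\eta/k}\gamma e^{\delta z}\mu(k).$$
If $z\le Z/2$, then $\eta/k\le R^{-0.6}$. If $z\ge Z/2$, then $\gamma e^{\delta z}\mu(k)\le1$. In both cases we get the first part of (b). If $z(t)\le-2$, then after time $t$ the function $z$ crosses $[-2,2]$. By \eqref{mono} this takes a time at least $3/V$. Since $\gamma=VY^2$, the second part of (b) follows.

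Finally, \eqref{symb} gives $\partial_1(\cS_z\vartheta_1)^1(t,0)=\sum_j(j+\eta)m_jf_j$. A direct computation shows that $\eta m_0=e^{-\delta h}G(z-h)$. By (c) and \eqref{mj}, we have $\eta m_0(f_0(1)-f_0(t))\lesssim\gamma^2\eta f_0(1)$. The terms $j\neq0$ nearly cancel in pairs. Indeed, $m_{-j}=m_j(1+O(\eta))$ for all $j$. Reflecting the walks, we get $f^{(r)}_{-j}=f_j^{(r)}(1+O(\gamma^2\eta))$ for $r\le\gamma^2$. Moreover, $m_jf_j\lesssim\gamma f_0$ for $j\ne0$, by \eqref{mj} and \eqref{ratio}. With \eqref{tail} we conclude that
$$\Big|\sum_{j\ne0}(j+\eta)m_jf_j\Big|\lesssim\eta+\gamma^2\eta\sum_{1\le j\le\gamma^2+1}j\,\gamma f_0\lesssim\gamma^7\eta f_0 .$$
This proves (d).
\end{proof}

\subsubsection{Estimates of the harmonics}
Let $\Sigma_n$ be the set of frequencies $\xi$ such that $|\xi_1|\le n$ and $\operatorname{dist}(\xi_2,\ZZ)\le n\eta$.

\begin{lem}\label{harm}
Let $n\ge2$, and let $\vartheta$ be a solution of \eqref{lin} with frequencies in $\Sigma_n$. Then, for $s\le t$,
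$$\|\vartheta(t)\|_\sigma\le3R^3\big(E(t)/E(s)\big)^n\|\vartheta(s)\|_\sigma .$$
\end{lem}

\begin{proof}
The modes with $\xi_1=0$ are constant in time. The others split into chains $g_j=\widehat\vartheta(\pm m,x+j)$, with $1\le m\le n$ and $|x|\le n\eta$. They satisfy
$$\dot g_j=\frac\gamma2e^{\delta z}(M_{j-1}g_{j-1}+M_{j+1}g_{j+1}),\qquad M_j=M(mk,x+j).$$
Let $\Lambda$ be the norm on $\ell^2$ of the symmetric matrix whose only nonzero entries are $a_j=\frac12\sqrt{M_jM_{j+1}}$, at the places $(j,j+1)$ and $(j+1,j)$. We claim that
\begin{equation}\label{claim}
\gamma e^{\delta z}\Lambda\le n\gamma e^{\delta z}\mu(k)+1 .
\end{equation}

The vectors $(mk,x+j)$ and $(mk,x+j+1)$ have determinant $mk$. So the product of their lengths is at least $\max(mk,(mk)^2)$. Hence
$$\Lambda\le2\sup_ja_j\le\min\big((mk)^{1-\alpha/2},(mk)^{-\alpha}\big)\le3n^{1-\alpha/2}\mu(k).$$
This proves \eqref{claim} when $n\ge3^{2/\alpha}$. It also proves it when $n<3^{2/\alpha}$ and $z\ge Z/2$, because then $\gamma e^{\delta z}\mu(k)\le\gamma R^{-1/2}$.

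In the remaining case $|x|/k\lesssim R^{-0.6}$. Replacing $x$ by $0$ multiplies each $a_j$ by $1+O(R^{-0.6})$, and so it changes $\gamma e^{\delta z}\Lambda$ by $O(\gamma R^{-0.6})$. It is therefore enough to show that $\Lambda\le n\mu(k)$ when $x=0$. In that case $a_{-1-j}=a_j$ and $a_0\ge a_1\ge\cdots$. Put $\Lambda_0^2=2(a_0^2+a_1^2)$. For a real sequence $(u_j)$, we add the inequalities
$$2a_0u_0u_1\le\frac{\Lambda_0}2u_0^2+\frac{2a_0^2}{\Lambda_0}u_1^2,\qquad2a_j|u_ju_{j+1}|\le\frac{2a_1^2}{\Lambda_0}u_j^2+\frac{\Lambda_0}2u_{j+1}^2\quad(j\ge1)$$
and their reflections. Since $\Lambda_0^2\ge4a_1^2$, this gives $\Lambda\le\Lambda_0$. With $\tau=(mk)^2$, we have
$$2a_0^2=\mu(mk)^2,\qquad\frac{a_1^2}{a_0^2}=\frac{M_2}{M_0}\le\frac\tau{\tau+4}.$$
If $m=1$, it follows that $\Lambda\le\sqrt2\,\mu(k)\le n\mu(k)$. If $m\ge2$, then $k^2\le\tau/4$, and
$$\Lambda^2\le m^2\mu(k)^2\,\frac{1+\tau/4}{1+\tau}\cdot\frac{2\tau+4}{\tau+4}\le m^2\mu(k)^2 .$$
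The claim is proved.

Now let $Q=\sum_j(mk)^\alpha M_j|g_j|^2$. The weights $(mk)^\alpha M_j$ are at most $1$, and their logarithmic derivatives with respect to $z$ lie in $[-6,0]$. Thus
$$\dot Q\le\big(6\max(-\dot z,0)+2\gamma e^{\delta z}\Lambda\big)Q .$$
By \eqref{claim} and Lemma \ref{mode}(b), $Q(t)^{1/2}\le e^4(E(t)/E(s))^n\|g(s)\|_{\ell^2}$. Since $\|\dot g\|_{\ell^2}\le\gamma e^{(1+\alpha)z}Q^{1/2}$, integration in time gives the lemma for $\sigma=0$, with the constant $R^3$.

Conjugating $\mathcal L$ by the weight $e^{\sigma|\xi_2|}$ changes it by an operator of norm at most $\sigma R^3\le R^{-3}$. The general case follows from Duhamel's formula and Gronwall's lemma.
\end{proof}

\subsubsection{Nonlinear estimates}\label{nonlin}
We now prove Proposition \ref{amp}. Let $N=\lceil R^3\rceil$ and $\sigma_n=R^{-6}(1-\frac n{2N})$. For $2\le n\le N$, define $\vartheta_n$ by
$$\partial_t\vartheta_n=\mathcal L\vartheta_n-\sum_{i+j=n}\cS_z\vartheta_i\cdot\nabla\vartheta_j,\qquad\vartheta_n(0)=0 .$$
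This function is symmetric and has frequencies in $\Sigma_n$. The numbers $N$, $\eta^{-1}$, $\sigma_n^{-1}$ and $(\sigma_{n-1}-\sigma_n)^{-1}$ are at most $R^{10}$, and $|\cS_z(\xi)|\le R^3\langle\xi\rangle$ by \eqref{symb2}. Young's inequality therefore gives
$$\|\cS_z\vartheta_i\cdot\nabla\vartheta_j\|_{\sigma_n}\le R^{C}\|\vartheta_i\|_{\sigma_i}\|\vartheta_j\|_{\sigma_j}\qquad(i+j=n),$$
with an absolute constant $C$. By Lemma \ref{mode}(a), Lemma \ref{harm} and induction, we obtain $\|\vartheta_n\|_{\sigma_n}\le c_nR^{(C+4)(2n-1)}E^n$. Here $c_1=1$ and $c_n=\sum_{i+j=n}c_ic_j\le4^n$. Hence there is an absolute constant $C_1$ such that
\begin{equation}\label{series}
\|\vartheta_n(t)\|_{C^5}+\|\cS_z\vartheta_n(t)\|_{C^5}\le\big(R^{C_1}E(t)\big)^n\qquad(1\le n\le N).
\end{equation}
We fix
$$P=2C_1+10,\qquad\epsilon_1=b\,e^{\delta h}/f_0(1),\qquad\beta=R^{-C_1-6}.$$
Then $\beta^2=bR^{-2}$, and Lemma \ref{mode}(a) gives $\epsilon_1R^{C_1}E(1)\le\beta$.

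For $0\le\epsilon\le\epsilon_1$, set
$$W^a=-\gamma\sin X_2+\sum_{n=1}^N\epsilon^n\vartheta_n .$$
By \eqref{series}, the sum and its velocity are at most $2\beta E(t)/E(1)$ in $C^5$. The terms $n\ge2$ contribute at most $2\beta^2$. The function $W^a$ solves the equation up to an error $r$ with $\|r\|_{C^4}\lesssim N^2\beta^N$.

Let $W=W^a+\phi$ be the exact solution with the same datum. Then
$$\partial_t\phi+\cS_zW\cdot\nabla\phi+(\cS_z\phi)^1\partial_1W^a+(\cS_z\phi)^2\partial_2W^a=-r .$$
We have $\|\partial_2W^a\|_{C^4}\lesssim\gamma$. By Lemma \ref{mode}(b) we also have $e^{-\delta z}\|\partial_1W^a\|_{C^4}\lesssim1$. We perform the $H^4$ energy estimate on the torus with normalized measure, where the Sobolev constants are $O(\eta^{-1/2})$. Using \eqref{symb2}, we get
$$\frac d{dt}\|\phi\|_{H^4}\le C\gamma R^{2.4}\|\phi\|_{H^4}+e^{2Y}\|\phi\|_{H^4}^2+e^{-2N}.$$
Since $C\gamma R^{2.4}\le N/2$, the solution exists on $[0,1]$ and $\|\phi\|_{H^4}\le e^{-N}$. Consequently, with $W'=W+\gamma\sin X_2-\epsilon\vartheta_1$,
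\begin{equation}\label{rest}
\|W'\|_{C^1}+\|\cS_zW'\|_{C^1}\le3bR^{-2}.
\end{equation}

We define the cell as follows. As $\lambda$ goes from $0$ to $1/2$, we take $-\gamma'\sin X_2$ with $\gamma'$ increasing from $0$ to $\gamma$. As $\lambda$ goes from $1/2$ to $1$, we take the above solution $W$ with $\epsilon$ increasing from $0$ to $\epsilon_1$. Both parameters are smooth functions of $\lambda$, constant near $1/2$. The family is smooth because smooth solutions depend smoothly on parameters.

If $z(t)\le-2$, then $W+\gamma\sin X_2=O(e^{-cY^2})$ in $H^4$, uniformly in $\epsilon$. Its contribution to $\cN(t)$ is $O(e^{Y}\eta^{-1}e^{-cY^2})$, which is less than $e^{\delta z}$. This proves (1). Lemma \ref{mode}(d) and \eqref{rest} give (2), because $\epsilon_1\eta f_0(1)\le bR^{-0.8}$. Property (3) and the bound $|\nabla w_1|\le2\gamma e^z$ follow in the same way from the smallness of $W+\gamma\sin X_2$.

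By Lemma \ref{mode}(c), we have $f_0(t_*)\ge f_0(1)/2$. By \eqref{rest}, the Fourier coefficient of $W_1(t_*)$ at $(1,\eta)$ then has modulus at least $b/10$. So $|\partial_1W_1(t_*)|\ge b/10$ at some point. Along the trajectory through this point,
$$\frac d{dt}\partial_1W_1=-\partial_1\cS_zW_1\cdot\nabla W_1=O(\gamma).$$
Hence $|\partial_1W_1|\ge b/20$ along it on $[t_*-b/R,t_*]$. On this interval $e^{-z}\ge R^{-1/2}$, and (4) follows. \qed

\subsection{Growth of the deformation}
We first reach a large deformation, at a finite but large cost.

\begin{lem}\label{start}
For every $L\ge1$ there is an admissible solution such that $L\le y(1)\le L+1$ and $d_{CL}(y)\le1/2$. Its initial density can be taken arbitrarily small in $L^\infty$, with support in an arbitrarily small ball around the origin.
\end{lem}

\begin{proof}
Let $y$ be a path with $-1\le y\le L+2$, and let $h\in[0,L+1]$ be an integer. For small $a>0$, consider the periodic solutions of \eqref{cellL} with data
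$$-\lambda a\,e^{-\delta h}\cos(e^{2h}X_1)\sin X_2,\qquad0\le\lambda\le1 .$$
By energy estimates they exist on $[0,1]$ and stay within $O(a^2)$ of their data in $H^4$, with constants depending only on $L$ and $\alpha$. They form a symmetric cell. By \eqref{symb} with $z=y$, its strain at the origin is
$$a\,e^{\delta(y-h)}M(e^{2h-2y},1)+O(a^2)=aG(y-h)+O(a^2).$$

Starting from the zero solution, we insert these cells at the origin by Proposition \ref{insert}, with $\varepsilon\le a^2$, letting $h$ run cyclically through its values. Each full round adds to $\dot y$ a function with values in $[ca,Ca]$, up to an error $O(a^2)$ in $L^1$. Here $c$ and $C$ do not depend on $L$. We stop as soon as $y(1)\ge L$, which takes at most $2L/(ca)$ rounds. The total error is $O(a)$, hence at most $1/2$ for small $a$. In particular $-1\le y\le L+2$ throughout. The last assertion follows from Proposition \ref{insert}(1).
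\end{proof}

From then on, increasing the deformation is cheap.

\begin{prop}\label{gen}
There is $C_*\ge1$, depending only on $\alpha$, with the following property. Let $(v,\rho)$ be admissible and assume that
$$Z\le z(1)\le Z+1,\qquad d_V(y)\le1-R^{-1/4},\qquad 1\le V\le e^{\sqrt Z}/C_* .$$
Let $t_*$ be the first time at which $z=Z/2$, and let $\varepsilon'>0$. Then there is an admissible solution $(v',\rho')$, with path $y'$, such that:
\begin{enumerate}
\item[(a)] $\frac{11}{10}Z\le y'(1)-Y\le\frac{11}{10}Z+1$ and $d_{C_*V}(y')\le d_V(y)+R^{-1/4}$.
\item[(b)] $(\rho'-\rho)(0)$ is supported in $\{|x|\le\varepsilon'\}$ and has $B^\delta_{\infty,1}$ norm at most $R^{-1}$. The two solutions differ by at most $\varepsilon'$ in $L^\infty([0,1];L^2\cap L^\infty)$.
\item[(c)] If $y\le Y+Z/2+1$ on $[0,t]$, then $|y'-y|\le R^{-1/4}$ on $[0,t]$. If $y\le Y-3$ on $[0,t]$, then
$$\int_0^t\|\nabla(v'-v)\|_{L^\infty}d\tau\le R^{-1}\exp\big(\max_{[0,t]}y\big).$$
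\item[(d)] For some $\varepsilon''>0$, every continuous pair $(u,\theta)$ within $\varepsilon''$ of $(v',\rho')$ in $L^\infty([0,1]\times\RR^2)$ satisfies
$$\int_0^{t_*}\|\operatorname{curl}u\|_{L^\infty}dt>R,\qquad\inf_{t_*\le t\le1}\|\theta(t)\|_{C^\delta}>Y .$$
\end{enumerate}
\end{prop}

\begin{proof}
For each integer $i\in[\frac45Z,\frac65Z-1]$, choose $h_i\in[i,i+1]$ with $e^{2h_i}\in\NN$. A \emph{round} consists in inserting at the origin, one after the other, the amplifiers with centers $h_i$. Each one is built over the current path, with $C_*V$ in place of $V$. We perform rounds until $z(1)\ge\frac{11}{10}Z$. Just after the very first amplifier we insert one more cell, described below, at a point off the axes. In each use of Proposition \ref{insert}, we take $\varepsilon$ as small as needed.

\smallskip\noindent\underline{Proof of (a).}
By Propositions \ref{insert}(3) and \ref{amp}(2), an amplifier adds $bG(z-h_i)$ to $\dot y$, up to an error at most $2bR^{-1/2}$ in $L^1$. The extra cell has an arbitrarily small effect on $\dot y$, by Proposition \ref{insert}(4). During a round the path moves by less than $1$. Hence there are $c_0,C_0>0$ such that the sum of the main terms of a round lies in $[0,C_0b]$, and is at least $c_0b$ at the times when $0.85Z\le z\le1.15Z$. Put $C_*=1+4C_0/c_0$.

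As long as the number of rounds is at most $4V/(c_0b)$, the accumulated error is $O(VZR^{-1/2})$, which is less than $R^{-1/4}$. So the current path satisfies the bound on $d_{C_*V}$ stated in (a). It also satisfies $Z-1\le z(1)\le\frac{11}{10}Z+1$. Thus Proposition \ref{amp} keeps applying.

Let $t'$ be the last time at which the initial path has $z=0.9Z$. By \eqref{mono}, $1-t'\ge Z/(20V)$. On $[t',1]$ all the successive paths satisfy $0.85Z\le z\le1.15Z$. Each round therefore raises $y(1)$ by at least $c_0bZ/(30V)$. So the process stops within $4V/(c_0b)$ rounds, which proves (a). The number of inserted cells is $O(VZ/b)$, hence at most $R^{P+1}$.

\smallskip\noindent\underline{The extra cell, and proof of (d).}
Let $(\widetilde v,\widetilde\rho)$ be the solution obtained after the first amplifier. Let $\widetilde\psi$ be its flow and $\ell$ the corresponding scale. Since $\widetilde\rho(t,0)=0$, Propositions \ref{insert}(3) and \ref{amp}(3) give
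\begin{equation}\label{hold}
|\widetilde\rho(t,x)-\widetilde\rho(t,0)|\ge\frac\gamma4|x|^\delta\qquad\text{for }x=\big(0,\tfrac\pi2\ell e^{-z(t)}\big),\quad t_*\le t\le1 .
\end{equation}

By Proposition \ref{insert}(3) again, the trajectories of $\ell^{-1}\widetilde v(t,\ell\,\cdot)$ converge to those of $Ax+\cS w_1$ as $\varepsilon\to0$. Proposition \ref{amp}(4) then provides a point $x_0$, arbitrarily close to the origin, such that $\xi(t)=\ell^\alpha\nabla\widetilde\rho(t,\widetilde\psi(t,x_0))$ satisfies
$$|\xi|\le3\gamma e^z\ \text{ on }[0,1],\qquad|\xi_1|\ge b/R\ \text{ on }[t_*-b/R,t_*].$$
Moving $x_0$ slightly, we may assume that it lies on neither axis. Since $\widetilde\rho$ is transported, $\xi(t)=F(t)^{-T}\xi(0)$ with $F=\nabla\widetilde\psi(\cdot,x_0)$. A plane wave does not interact with itself, so
$$w_\lambda(t,x)=\lambda e^{\delta Y/2}\cos(\xi(t)\cdot x)$$
is a cell over $F$. This is the extra cell. Its size is at most $3\gamma e^{\delta y-\delta Y/2}$.

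On $[t_*-b/R,t_*]$ its vorticity oscillates with amplitude $e^{\delta Y/2}|\xi_1||\xi|^{-\alpha}\ge R^{5P}bR^{-2}$. By Proposition \ref{insert}(3), after its insertion we have
$$\int_0^{t_*}\|\omega\|_{L^\infty}dt\ge\frac12R^{3P-3}>R .$$
The left-hand side is lower semicontinuous under uniform convergence of the velocity. The inequality \eqref{hold}, with $\gamma/5$ in place of $\gamma/4$, is stable under small uniform perturbations, and $\gamma\ge Y^2$. All the remaining insertions are arbitrarily small in $L^\infty$, so (d) follows.

\smallskip\noindent\underline{Proof of (b) and (c).}
At the times when $z\le Z/2+2$, we have $G(z-h_i)\lesssim R^{-0.3}$. Summing over the $O(VZ/b)$ cells gives the first part of (c). It holds for the intermediate paths as well.

At the times when $z\le-2$, every inserted cell has size at most $e^{\delta y-\delta Y/3}\le R^{-3P}e^{\delta y}$. This applies at $t=0$, and also on $[0,t]$ under the second assumption of (c). We sum the estimates (1) and (2) of Proposition \ref{insert} over at most $R^{P+1}$ cells. This gives (b) and the second part of (c).
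\end{proof}

\subsection{Existence and blow-up}
Let $Z_0$ be large, and set
$$Z_n=\Big(1+\frac1{10(\kappa+1)}\Big)^nZ_0,\qquad R_n=e^{Z_n},\qquad Y_n=\kappa Z_n .$$
Then $Y_{n+1}+Z_{n+1}=Y_n+\frac{11}{10}Z_n$. Let $(v_0,\rho_0)$ be the admissible solution given by Lemma \ref{start} with $L=Y_0+Z_0$, and put $V_n=C_*^nCL$. For $Z_0$ large we have $C_*V_n\le e^{\sqrt{Z_n}}$ for all $n$, and $\sum_nR_n^{-1/4}\le1/2$.

We can therefore apply Proposition \ref{gen} repeatedly. It produces admissible solutions $(v_n,\rho_n)$, with paths $y_n$ such that
$$Y_n+Z_n\le y_n(1)\le Y_n+Z_n+1,\qquad d_{V_n}(y_n)\le\frac12+\sum_{m<n}R_m^{-1/4}.$$
Let $t_n$ be the first time at which $y_n=Y_n+Z_n/2$. At step $n$ we choose $\varepsilon'_n\le2^{-n-2}\min(\varepsilon_0,\varepsilon''_0,\dots,\varepsilon''_{n-1})$.

By (b), the data $\rho_n(0)$ converge in $L^2\cap B^\delta_{\infty,1}$ to a function $\rho^0$. It is smooth outside the origin, because the supports of the increments shrink to the origin. By the last assertion of Lemma \ref{start}, we can arrange that its support and its $L^\infty$ norm are as required. Again by (b), $(v_n,\rho_n)$ converges in $\mathcal C([0,1];L^2\cap L^\infty)$ to a weak solution $(v,\rho)$ of \eqref{B} with data $(0,\rho^0)$.

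Fix $n$. The first part of (c) and an induction give
$$y_m\le Y_n+Z_n/2+1\quad\text{on }[0,t_n],\qquad\text{for all }m\ge n .$$
For large $m$ the right-hand side is less than $Y_m-3$. The second part of (c) then shows that $\int_0^{t_n}\|\nabla v_m\|_{L^\infty}dt$ is bounded uniformly in $m$. By \eqref{apriori} and Fatou's lemma, $v\in\widetilde L^\infty_{t_n}B^1_{\infty,1}$ and $\rho\in\widetilde L^\infty_{t_n}B^\delta_{\infty,1}$. Each dyadic block is continuous in time, so $(v,\rho)\in\mathcal C([0,t_n];\cX)$. By Proposition \ref{local}, it coincides on $[0,t_n]$ with the maximal solution. Hence $t_n<T^*$ for every $n$.

On the other hand, (d) and our choice of the numbers $\varepsilon_m'$ give
$$\int_0^{t_n}\|\omega\|_{L^\infty}dt>R_n,\qquad\inf_{t_n\le t\le1}\|\rho(t)\|_{C^\delta}>Y_n .$$
The vorticity of the maximal solution is bounded on every compact subinterval of $[0,T^*)$. Therefore $T^*=\sup_nt_n\le1$. Letting $n\to\infty$ in the last two inequalities, we obtain the two divergences stated in Theorem \ref{main}. \qed

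\begin{thebibliography}{99}

\bibitem{AHK} H. Abidi, T. Hmidi and S. Keraani, \emph{On the global well-posedness for the axisymmetric Euler equations}, Math. Ann. 347 (2010).

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BC} J. Bang and A. Cheskidov, \emph{Sharp finite-time blow-up for unforced axisymmetric Euler without swirl via multiscale data}, arXiv:2611.18151.

\bibitem{BL} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).

\bibitem{Ch} D. Chae, \emph{Global regularity for the 2D Boussinesq equations with partial viscosity terms}, Adv. Math. 203 (2006).

\bibitem{CH} J. Chen and T. Y. Hou, \emph{Finite time blowup of 2D Boussinesq and 3D Euler equations with $C^{1,\alpha}$ velocity and boundary}, Comm. Math. Phys. 383 (2021).

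\bibitem{CHX} Chen, Hou and Xiang, \emph{On finite-time blow-up of the 2D inviscid Boussinesq equations}, preprint, 2026.

\bibitem{CMZ1} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\RR^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, arXiv:2308.12197.

\bibitem{CMZ2} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time blow-up for the hypodissipative Navier Stokes equations with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$}, Arch. Ration. Mech. Anal. 250 (2026).

\bibitem{Da} M. Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.

\bibitem{EP} T. M. Elgindi and F. Pasqualotto, \emph{From instability to singularity formation in incompressible fluids}, arXiv:2310.19780.

\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).

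\bibitem{HKR} T. Hmidi, S. Keraani and F. Rousset, \emph{Global well-posedness for a Boussinesq--Navier--Stokes system with critical dissipation}, J. Differential Equations 249 (2010).

\bibitem{HR} T. Hmidi and F. Rousset, \emph{Global well-posedness for the Euler--Boussinesq system with axisymmetric data}, J. Funct. Anal. 260 (2011).

\bibitem{HL} T. Y. Hou and C. Li, \emph{Global well-posedness of the viscous Boussinesq equations}, Discrete Contin. Dyn. Syst. 12 (2005).

\bibitem{JMWZ} Q. Jiu, C. Miao, J. Wu and Z. Zhang, \emph{The two-dimensional incompressible Boussinesq equations with general critical dissipation}, SIAM J. Math. Anal. 46 (2014).

\bibitem{MS} L. D. Meshalkin and Ya. G. Sinai, \emph{Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid}, J. Appl. Math. Mech. 25 (1961).

\bibitem{SD} R. K. Scott and D. G. Dritschel, \emph{A self-similar cascade of instabilities in the surface quasigeostrophic system}, arXiv:1309.6866.

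\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \emph{Finite-time blow-up for axisymmetric Euler equations with swirl}, arXiv:2612.10322.

\bibitem{Su} S. Sulaiman, \emph{On the global existence for the axisymmetric Euler--Boussinesq system in critical Besov spaces}, arXiv preprint, March 2012.

\bibitem{Vi} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. 145 (1998).

\bibitem{WZ} H. Wang and Z. Zhang, \emph{A frequency localized maximum principle applied to the 2D quasi-geostrophic equation}, Comm. Math. Phys. 301 (2011).

\bibitem{Zh} F. Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.

\end{thebibliography}

\end{document}
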